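\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\fF}{{\mathcal F}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\p}{\partial}
\newcommand{\Poly}{\operatorname{Poly}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

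\title[Symplectic Fillings of Positive Braids]{Symplectic Fillings of
Positive Braids and Holomorphic Curves with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the transverse closure of a positive braid bounds exactly one
symplectic surface in the $4$--ball up to isotopy, and that all
factorizations of a positive braid into positive half twists are Hurwitz
equivalent. Uniqueness holds more generally for every braid that becomes
positive after multiplication by the Garside element $\Delta$, and for these
braids we give a combinatorial criterion for the existence of a filling.
Uniqueness fails if $\Delta$ is replaced by $\Delta^2$. It follows that the
Milnor fiber is the only symplectic filling of the link of a plane curve
singularity, and that all oriented exact Lagrangian fillings of a Legendrian
positive braid closure are smoothly isotopic. The results come from a
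compactness theorem for holomorphic curves whose boundaries slide over a
fixed braid diagram.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $B^4 \subset \CC^2$ be the closed unit ball, with the symplectic form
$\omega_0 = d\lambda_0$, where
$\lambda_0 = \frac12 \Im(\bar x\,dx + \bar y\,dy)$. An oriented link
$K \subset S^3$ is \emph{transverse} if $\lambda_0|_K > 0$. A
\emph{symplectic filling} of $K$ is a compact embedded symplectic surface
$F \subset B^4$ which meets $S^3$ transversely along its oriented boundary
$\p F = K$. Two fillings are \emph{equivalent} if they are joined by a smooth
family of fillings of~$K$.

By work of Rudolph \cite{Rud1} and Boileau--Orevkov \cite{BO}, the links
that have a filling are the closures of quasipositive braids. The question
of how many fillings a link has is the relative form of the symplectic
isotopy problem. In general there can be infinitely many \cite{BV}. The
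basic links for which one expects a unique filling are the closures of
positive braids, which include the positive torus links and the links of all
plane curve singularities. These links have been central to the study of
Lagrangian fillings; see \cite{Cas} for a recent comparison of the Lagrangian
and symplectic questions.

We prove uniqueness for all positive braids, and for a larger class which is
optimal in a sense explained below (Theorem~\ref{thm:fillings} and
Example~\ref{ex:sharp}). The underlying statement concerns the braid group:
every factorization of such a braid into half twists can be read off from any
given diagram of a suitable form (Theorem~\ref{thm:factor}). We obtain a
symplectic characterization of the Milnor fiber (Corollary~\ref{cor:Milnor}),
a smooth unknottedness theorem for Lagrangian fillings
(Corollary~\ref{cor:Lag}), and a complete obstruction to fillability within
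the class (Corollary~\ref{cor:obstruction}).

The strategy resembles that of Wendl's theorem \cite{Wen} that the minimal fillings
of a planar contact manifold arise from factorizations of the monodromy of
\emph{any given} planar open book. There, a decomposition of the boundary
determines a moduli space of holomorphic curves in an arbitrary filling. The
curves have simple and distinct ends, which keeps multiple covers under
control, and they are automatically regular. The few degenerations that
remain are the factors of the monodromy. Here a braid
diagram plays the role of the open book. We use Wendl's idea of
extending a holomorphic foliation from infinity over the whole filling,
in order to braid a symplectic surface relative to its boundary.

\section{Main results}
\label{sec:results}

\subsection{Factorizations into bands}

Fix $d \ge 2$. Let $B_d$ be the braid group, with standard generators
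$\sigma_1,\dots,\sigma_{d-1}$, and let $\Delta \in B_d$ be the Garside
element, i.e.\ the positive half turn of all $d$ strands. A \emph{band} is a
conjugate of $\sigma_1$. A \emph{factorization} of $\beta \in B_d$ is a
possibly empty tuple of bands whose product is $\beta$, and $\beta$ is
\emph{quasipositive} if it has one. Two factorizations are \emph{Hurwitz
equivalent}, written $\fF \sim \fF'$, if they are related by the moves
$$
(\dots,a,b,\dots) \longleftrightarrow (\dots,aba^{-1},a,\dots).
$$
Simultaneous conjugation of all factors is not allowed.

\begin{defn}
A braid is \emph{nearly positive} if it equals $W\Delta^{-1}$ for some
positive word $W = \sigma_{i_1}\cdots\sigma_{i_n}$, that is, if its Garside
infimum is at least~$-1$.
\end{defn}

This class contains the positive braids. It also contains all products
$PA^{-1}$ with $P$ positive and $A$ a positive permutation braid.

Call $I \subset \{1,\dots,n\}$ a \emph{$\Delta$--subword} of $W$ if the
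letters in the positions $I$ multiply to $\Delta$. Equivalently, they form a
reduced word for the longest permutation. For $k \notin I$, let $u_k$ be the
product of those letters of $I$ that precede position $k$, and set
$t_k = u_k\sigma_{i_k}u_k^{-1}$. Listing the $t_k$ in increasing order of
$k$ gives a factorization $\fF(W,I)$ of $W\Delta^{-1}$.

\begin{thm}
\label{thm:factor}
Let $W$ be any positive word and $\beta = W\Delta^{-1}$.
\begin{enumerate}
\item Every factorization of $\beta$ is Hurwitz equivalent to $\fF(W,I)$ for
some $\Delta$--subword $I$ of~$W$.
\item Any two factorizations of $\beta$ are Hurwitz equivalent.
\end{enumerate}
\end{thm}

\begin{cor}
\label{cor:positive}
Every factorization of a positive braid $\sigma_{j_1}\cdots\sigma_{j_m}$ is
Hurwitz equivalent to $(\sigma_{j_1},\dots,\sigma_{j_m})$.
\end{cor}

The closest earlier results concern three strands. Orevkov
\cite{Ore1,Ore2} showed that the factorizations of an arbitrary $3$--braid
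are obtained by deleting letters from a Garside form, and the shape of
Theorem~\ref{thm:factor}(1) is modeled on his result. See also \cite{Dat}
for powers of $\Delta$ in $B_3$. For more strands there are stable results,
in which one first adds full twists or allows pairs of nodes to be created
\cite{KK,AKS}. Orevkov's description cannot extend to all braids, since a
$4$--braid can have infinitely many Hurwitz classes \cite{BV}.

\subsection{Classifying symplectic fillings}

Represent $\beta$ by a smooth loop of $d$--element subsets
$\{b_j(\theta)\} \subset \CC$, scaled so that
\begin{equation}
\label{eqn:small}
|\Im(\bar b_j b_j')| < 1/2 .
\end{equation}
The cone $\{(re^{i\theta}, r\,b_j(\theta))\ |\ r > 0\}$ meets $S^3$ in a
transverse link $K_\beta$, the \emph{transverse closure} of $\beta$. Up to
transverse isotopy it depends only on the conjugacy class of~$\beta$.

\begin{thm}
\label{thm:fillings}
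Suppose $K$ is transversely isotopic to the closure of a nearly positive
braid. Then any two symplectic fillings of $K$ are equivalent. If the braid
is positive, $K$ has exactly one filling up to equivalence.
\end{thm}

\begin{cor}
\label{cor:Milnor}
Let $F \subset B^4$ be a Milnor fiber of a reduced plane curve singularity,
with the Milnor ball rescaled to $B^4$. Then every symplectic filling of
$\p F$ is equivalent to~$F$.
\end{cor}

\begin{proof}
Choose unitary coordinates in which the $y$--axis is not tangent to the
singular curve. The Puiseux expansions show that its sheets over a small
circle $|x| = \epsilon$ form a positive braid $\beta$. The ellipsoids
$|x|^2 + t|y|^2 = \epsilon^2$, $0 < t \le 1$, are transverse to the curve.
Identifying them linearly with $S^3$ and letting $t \to 0$ gives a transverse
isotopy from the link of the singularity to $K_\beta$. Finally, $\p F$ is a
small perturbation of that link.
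\end{proof}

Shevchishin \cite{She} and Siebert--Tian \cite{ST} proved local isotopy
theorems for pseudoholomorphic curves that converge to a singular one along
with their almost complex structures. In Corollary~\ref{cor:Milnor}, nothing
is assumed about the surface except its boundary.

\begin{cor}
\label{cor:Lag}
Let $\Lambda \subset S^3$ be an oriented Legendrian link whose positive
transverse push-off is the closure of a nearly positive braid. Then all
oriented exact Lagrangian fillings of $\Lambda$ are smoothly isotopic as
properly embedded surfaces in~$B^4$.
\end{cor}

\begin{proof}
An exact filling has no closed components \cite{Gro}. An oriented Lagrangian
filling without closed components can be perturbed by a small isotopy to a
symplectic filling of the positive push-off \cite{Eli,CGHS}. Now apply
Theorem~\ref{thm:fillings}.
\end{proof}

This applies to the standard Legendrian closures of positive braids. Such a
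link can have infinitely many Lagrangian fillings up to Hamiltonian isotopy
\cite{CG}.

\begin{remark}
Closed symplectic surfaces of degree $d$ in $\CP^2$ are described by
factorizations of $\Delta^2 \in B_d$; see \cite{KK,Aur}. That one case of
Corollary~\ref{cor:positive} therefore removes the restriction $d \le 17$
from the isotopy theorem of \cite{ST}.
\end{remark}

\subsection{An obstruction, and the limits of uniqueness}

The same arguments decide whether a filling exists.

\begin{cor}
\label{cor:obstruction}
For $\beta = W\Delta^{-1}$ with $W$ a positive word, the following are
equivalent:
\begin{enumerate}
\item $K_\beta$ has a symplectic filling;
\item $\beta$ is quasipositive;
\item $W$ has a $\Delta$--subword.
\end{enumerate}
\end{cor}

The last condition can be tested in a single pass through $W$. Keep a letter
whenever it increases the length of the permutation formed by the letters
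kept so far, and check whether $d(d-1)/2$ letters have been kept
(cf.~\cite{KM}).

One cannot replace $\Delta^{-1}$ by $\Delta^{-2}$ in either theorem.

\begin{example}[cf.~\cite{Ore2}]
\label{ex:sharp}
Let $\beta = \sigma_1^2\sigma_2^2\sigma_1^2\sigma_2^2\Delta^{-2} \in B_3$.
Since
$\Delta^2 = \sigma_1\sigma_2^2\sigma_1\sigma_2^2
= \sigma_1^2\sigma_2\sigma_1^2\sigma_2$, this pure braid has the
factorizations
$$
(\sigma_1,\ u\sigma_1u^{-1})
\quad\text{and}\quad
(\sigma_1^2\sigma_2\sigma_1^{-2},\ v\sigma_2v^{-1}),
$$
where $u = \sigma_1\sigma_2^2$ and $v = \sigma_1^2\sigma_2\sigma_1^2$. Both
bands of the first induce the transposition $(12)$, and both bands of the
second induce $(23)$. So the two are not Hurwitz equivalent. Each of the
corresponding fillings consists of an annulus and a disk, and the two annuli
join different pairs of components of $K_\beta$. Hence the fillings are not
equivalent either.
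\end{example}

\section{Holomorphic curves and compactness}
\label{sec:compactness}

All curves in this section are holomorphic for the standard complex
structure. The unknown topology of a factorization will be carried by a
nonlinear Riemann--Hilbert boundary condition, of the kind studied for
single-valued functions in \cite{For}. We describe curves by their
Weierstrass polynomials, as in \cite{ST}. Because the complex structure is
integrable, interior singularities of the curves will need no special
treatment.

Let $\DD \subset \CC$ be the closed unit disk. Let $\Poly$ be the space of
monic polynomials of degree $d$ in $y$. It is an affine space over the vector
space $V$ of polynomials of degree less than $d$. We identify the open set
$\Conf \subset \Poly$ where the discriminant is nonzero with the space of
$d$--element subsets of $\CC$. Then $B_d = \pi_1(\Conf,z^0)$, where
$$
z^0 = \{\, j - \tfrac{d+1}{2}\ |\ j = 1,\dots,d \,\} = -z^0 .
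$$
Paths are composed from left to right. The generator $\sigma_i$ exchanges two
adjacent points counterclockwise, and $\Delta$ is the counterclockwise
rotation through~$\pi$.

Suppose $P : \DD \to \Poly$ is smooth, is holomorphic in the interior, and
maps $\p\DD$ into $\Conf$. Suppose also that $\pi_1(\Conf,P(1))$ has been
identified with $B_d$ by means of a path. If the discriminant of $P$ has only
simple zeros, then a system of disjoint paths from $1$ to these zeros defines
a factorization of the braid $P|_{\p\DD}$, unique up to Hurwitz equivalence.
Any embedded path from $1$ to one zero that avoids the others can be taken as
the first path of such a system.

In general, we replace $P$ by $P + c$ for $c$ in a small ball in $V$. The
values of $c$ for which the discriminant has a multiple zero form an analytic
subset of the ball, and this subset is proper by Sard's theorem. Its
complement is connected, so we obtain a well-defined Hurwitz class
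$\Mon(P)$. This class is unchanged by uniformly small deformations of~$P$.

Now fix a positive word $W = \sigma_{i_1}\cdots\sigma_{i_n}$ and angles
$0 < \theta_1 < \dots < \theta_n < 2\pi$. A diagram for $W$ consists of
smooth functions $f_1,\dots,f_d : [0,2\pi] \to \RR$ with the following
properties:
\begin{itemize}
\item They are constant near both endpoints, with
$f_j(0) = j - \frac{d+1}{2}$ and $\{f_j(2\pi)\} = z^0$.
\item Their values are pairwise distinct, except that the graphs in positions
$i_k$ and $i_k+1$ cross transversely at $\theta_k$.
\end{itemize}
Define a permutation $\nu$ by $f_j(2\pi) = -f_{\nu(j)}(0)$. We say that a
$d$--tuple of functions $h_j$ on $\RR$ is \emph{odd} if
$$
h_j(\theta + 2\pi) = -h_{\nu(j)}(\theta),
$$
and we extend $(f_j)$ to $\RR$ as an odd tuple.

A \emph{positive height function} is an odd tuple $(s_j)$ of smooth real
functions such that
\begin{equation}
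\label{eqn:positive}
s_p(\theta_k) < s_q(\theta_k)
\quad\text{whenever}\quad
f_p(\theta_k) = f_q(\theta_k),\ \ f_p'(\theta_k) > f_q'(\theta_k).
\end{equation}
These form a nonempty convex set. For any of them, the path
\begin{equation}
\label{eqn:z}
z(\theta) = \{ f_j(\theta) + i s_j(\theta) \}, \qquad \theta \in [0,2\pi],
\end{equation}
represents $W$ once its ends are joined to $z^0$ by moving points vertically.
Hence $e^{-i\theta/2}z(\theta)$ is a smooth loop in $\Conf$ representing
$W\Delta^{-1}$.

\begin{defn}
A \emph{boundary condition} is a smooth family $\{\psi_\theta\}_{\theta\in\RR}$
of diffeomorphisms of $\CC$, all equal to the identity outside some disk
$\{|z| \le R\}$, such that $\psi_{\theta+2\pi}(-z) = -\psi_\theta(z)$. A
\emph{solution} is a smooth map $P : \DD \to \Poly$, holomorphic in the
interior, such that the roots of $P(e^{i\theta})$ are
\begin{equation}
\label{eqn:bc}
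y_j(\theta) = e^{-i\theta/2}\,
\psi_\theta\big(f_j(\theta) + i s_j(\theta)\big)
\end{equation}
for some positive height function $(s_j)$.
\end{defn}

The height function is determined by $P$. We identify $\pi_1(\Conf,P(1))$
with $B_d$ by applying $\psi_0^{-1}$ and then moving points vertically. Thus
$\Mon(P)$ is a class of factorizations of $W\Delta^{-1}$. We write
$$
C_P = \{(x,y) \in \DD\times\CC\ |\ P(x)(y) = 0\}
$$
for the associated curve. It is reduced, since its boundary strands are
distinct. In terms of the two-valued function $w = x^{1/2}y$, condition
\eqref{eqn:bc} says that the $j$th strand lies on the properly embedded line
$$
\Gamma_j(\theta) = \psi_\theta\big(f_j(\theta) + i\RR\big).
$$

\begin{lemma}
\label{lemma:realize}
For every factorization $\fF$ of $W\Delta^{-1}$ there are a boundary
condition and a solution $P$ with $\fF \in \Mon(P)$.
\end{lemma}

\begin{proof}
We first realize $\fF$ by a holomorphic curve, as in Rudolph's theorem
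\cite{Rud1}. Let $T \subset \CC$ consist of disjoint closed disks, one for
each factor, joined to a base point by disjoint arcs. Define a continuous map
$T \to \Poly$ as follows. The base point goes to $z^0$. Each disk is mapped
holomorphically and meets the discriminant once, transversely. The arcs go to
paths in $\Conf$ chosen so that the resulting loops are the factors of $\fF$.
Since $\CC\setminus T$ is connected, Mergelyan's theorem approximates this map
uniformly by a polynomial map. Restrict the latter to a thin, smoothly
bounded, simply connected neighborhood of $T$, and compose with a Riemann map.
This gives $P : \DD \to \Poly$ and a path $\alpha$ from $z^0$ to $P(1)$ with
respect to which $\fF \in \Mon(P)$.

Choose a positive height function with $s_j(0) = 0$ for all $j$. There is a
smooth homotopy of loops in $\Conf$ from $e^{-i\theta/2}z(\theta)$ to
$P(e^{i\theta})$ in which the base point moves along $\alpha$. Isotopy
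extension, with $\theta$ as a parameter, produces a loop $g_\theta$ of
compactly supported diffeomorphisms taking the first loop to the second.
Moreover $g_0$ induces the same identification of fundamental groups as
$\alpha$. Set $\psi_\theta(z) = e^{i\theta/2}g_\theta(e^{-i\theta/2}z)$.
\end{proof}

For the rest of the section, fix $\fF$ and a boundary condition as in the
lemma. Let $\mM$ be the nonempty space of all solutions $P$ with
$\fF \in \Mon(P)$, in the $C^\infty$--topology. Define the bands
$$
T_k = (\sigma_{i_1}\cdots\sigma_{i_{k-1}})\,\sigma_{i_k}\,
(\sigma_{i_1}\cdots\sigma_{i_{k-1}})^{-1}, \qquad k = 1,\dots,n .
$$
We say that $\fF$ \emph{splits at $k$} if it is Hurwitz equivalent to a
factorization whose first factor is~$T_k$.

\begin{thm}
\label{thm:compactness}
If $\fF$ does not split at any $k$, then $\mM$ is compact.
\end{thm}

\begin{proof}
Let $P \in \mM$. All constants below are independent of $P$. We apply the
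maximum principle and the open mapping theorem on the normalization of $C_P$,
every component of which has nonempty boundary.

\textbf{Step 1}: We bound the heights in $L^1$. Let $A$ be the larger of $R$
and $\max|f_j|$. The function $|\Re w|$ is single-valued and subharmonic on
$C_P$, and it is at most $A$ on the boundary. So it is at most $A$
everywhere. Put $\kappa = \pi/(3A)$ and
$$
H(x) = \sum_{P(x)(y) = 0} \cos(\kappa\, x^{1/2}y),
$$
with roots counted with multiplicity. Since the cosine is even, $H$ is a
holomorphic function on $\DD$, and $H(0) = d$. Moreover
$$
\Re H = \sum \cos(\kappa\Re w)\cosh(\kappa\Im w)
\ \ge\ \tfrac12\sum\cosh(\kappa\Im w).
$$
Harnack's inequality now bounds $|w|$ over every compact subset of the open
disk. The mean value property, together with $|s_j| \le |\Im w| + R$ on the
$j$th strand, gives
\begin{equation}
\label{eqn:L1}
\sum_j\int_0^{2\pi}|s_j|\,d\theta \le C .
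\end{equation}

\textbf{Step 2}: We bound the energy
$E = \int_{C_P} d\Re w\wedge d\Im w$. The form $\Re w\,d\Im w$ is
single-valued, and by Stokes' theorem $E$ is its integral over $\p C_P$.
Deform the boundary by replacing $s_j$ with $ts_j$ in \eqref{eqn:bc}, for
$t \in [0,1]$. At $t = 0$ the integral does not depend on $P$. The maps
$(\theta,s)\mapsto\psi_\theta(f_j(\theta)+is)$ have bounded Jacobians, so the
area swept out during the deformation is at most a constant times
\eqref{eqn:L1}. Thus $E \le E_0$ for a constant~$E_0$.

\textbf{Step 3}: We separate the sheets near the boundary. Fix
$\theta_0 \in [0,2\pi)$, and set
$$
x_0 = e^{i\theta_0}, \qquad U_r = \{x \in \DD\ |\ |x - x_0| \le r\}.
$$
Near $x_0$ we use the branch of $x^{1/2}$ with value $e^{i\theta_0/2}$ at
$x_0$. Choose $\epsilon > 0$ so that the closed strips
$$
S_j = \psi_{\theta_0}\big(\{|\Re z - f_j(\theta_0)| \le \epsilon\}\big)
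$$
are pairwise disjoint, except that two of them coincide when $\theta_0$ is a
crossing. Next choose small $\delta,\epsilon' > 0$ with the following
properties. The set $U_\delta$ contains no crossing other than possibly
$x_0$. Whenever $e^{i\theta}\in U_\delta$, we have
$|f_j(\theta) - f_j(\theta_0)| \le \epsilon/2$, and $S_j$ contains the
$\epsilon'$--neighborhood of $\psi_\theta(t+i\RR)$ for every $t$ with
$|t - f_j(\theta_0)| \le \epsilon/2$.

Let $\ell(r)$ be the total length of the images under $w$ of the $d$ sheets
over the arc $\{|x-x_0| = r\}\cap\DD$. By the Cauchy--Schwarz inequality,
$$
\int_0^\delta \ell(r)^2\,\frac{dr}{r} \le \pi d\,E_0 .
$$
So there is a constant $\delta' \in (0,\delta)$ such that
$\ell(r) < \epsilon'$ for some $r\in[\delta',\delta]$ depending on $P$. We may
assume that this arc contains no zero of the discriminant. Each sheet over
the arc starts on one of the lines $\Gamma_j(\theta)$, and therefore stays in
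$S_j$.

Hence $w$ maps the whole boundary of $C_P|_{U_r}$ into $\bigcup S_j$. Let
$\Omega$ be a component of $\CC\setminus\bigcup S_j$. The compact set
$w(C_P|_{U_r})$ meets $\Omega$ in a set that is both open and closed in
$\Omega$. Since $\Omega$ is unbounded, this intersection is empty. We
conclude that over all of $U_r$ each strip contains exactly one sheet, except
that at a crossing the common strip $S_p = S_q$ contains two.

\textbf{Step 4}: Suppose $\theta_0 = \theta_k$. We claim that the two sheets
in $S_p$ do not meet over $U_r$. If they do, enlarge the strips slightly and
choose a small generic $c \in V$. The sheets of $P + c$ over $U_r$ are
distributed among the strips as before, and the discriminant has a simple
zero $x_*$ in the interior of $U_r$.

Let $e^{i\theta_-}$, with $\theta_- < \theta_k$, be the first point of
$U_r \cap \p\DD$. Consider a path that runs counterclockwise along $\p\DD$
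from $1$ to $e^{i\theta_-}$, and then inside $U_r$ to $x_*$. The loop around
$x_*$ based at $e^{i\theta_-}$ is the positive half twist of the two points in
$S_p$ along an arc in $S_p$. Such an arc is unique up to isotopy. By the
choice of $\delta$, we may take it to be the image under $\psi_{\theta_-}$ of
the straight segment joining the points $p$ and $q$ of $z(\theta_-)$.

Now undo the isotopy $e^{-i\theta/2}\psi_\theta$ along the first part of the
path. The loop based at $1$ becomes the half twist along this segment,
conjugated by the path $z|_{[0,\theta_-]}$. That path represents
$\sigma_{i_1}\cdots\sigma_{i_{k-1}}$, so the loop represents $T_k$. Thus
$\fF$ splits at $k$, contrary to assumption.

\textbf{Step 5}: We obtain $C^\infty$--bounds. By Steps 3 and 4, the curve
over $U_r$ consists of $d$ disjoint graphs $w = w_j(x)$, where
$w_j(e^{i\theta})\in\Gamma_j(\theta)$. On the arc $|x-x_0| = r$ the function
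$w_j$ is uniformly bounded, since $\ell(r) < \epsilon'$ and Step~1 applies at
the point $(1-r)x_0$.

Fix a holomorphic function $h_j$, smooth on $\DD$, with $\Re h_j = f_j$ on
$U_\delta\cap\p\DD$. Then $w_j - h_j$ maps $\p U_r$ into $D \cup i\RR$, where
$D$ is a fixed large closed disk about the origin. The complement of
$D\cup i\RR$ has only unbounded components, so as in Step~3 all of $U_r$ is
mapped into $D \cup i\RR$. By the open mapping theorem it is mapped into $D$.
Thus $w_j$ is uniformly bounded on $U_{\delta'}$.

The graph of $w_j$ has its boundary on the fixed totally real surface
$\{(e^{i\theta},w)\ |\ w\in\Gamma_j(\theta)\}$. If the derivative of $w_j$
were not uniformly bounded on $U_{\delta'/2}$, rescaling as in
\cite[\S4.2]{MS} would produce a nonconstant bounded holomorphic function. It
would be defined either on $\CC$, or on a half plane with boundary values in a
compact subarc of some $\Gamma_j(\theta)$. The first case contradicts
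Liouville's theorem. In the second case, recall that a compact arc in $\CC$ is
polynomially convex. The maximum principle for bounded functions then
confines the whole image to the arc, so the function is constant.

The derivatives are therefore bounded, and the elliptic estimates for totally
real boundary conditions \cite[Appendix~B]{MS} bound all higher derivatives on
$U_{\delta'/4}$. Finitely many such sets cover $\p\DD$. Hence every sequence
in $\mM$ has a subsequence $P^m$ converging in $C^\infty(\DD)$ to a map $P$.
The limit satisfies \eqref{eqn:bc} for an odd tuple $(s_j)$ which obeys the
weak form of the inequalities \eqref{eqn:positive}.

\textbf{Step 6}: We show that these inequalities remain strict. Suppose that
$s_p(\theta_k) = s_q(\theta_k)$, where $f_p'(\theta_k) > f_q'(\theta_k)$, and
let $x_0 = e^{i\theta_k}$. By Step~4 the functions $g^m = w^m_p - w^m_q$ have
no zeros on $U_{\delta'}$. Near $x_0$ they converge in $C^1$ to a function
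$g$ with $g(x_0) = 0$.

Let $\xi$ and $\zeta$ be the images of $1$ and $i$ under the derivative of
$\psi_{\theta_k}$ at $f_p(\theta_k) + is_p(\theta_k)$. They form a positive
basis of $\RR^2$, and at $x_0$ we have
$$
\p_\theta g = (f_p' - f_q')\,\xi + (s_p' - s_q')\,\zeta .
$$
So $(\p_\theta g,\zeta)$ is a positive basis too. The inward normal
derivative of $g$ is $i\,\p_\theta g$. It follows that $dg(x_0)$ is invertible
and that $dg(x_0)^{-1}\zeta$ points into $\DD$. By the inverse function
theorem, for large $m$ the image of $g^m$ contains a circular sector of fixed
size, with vertex $g^m(x_0)$ and axis in the direction~$\zeta$.

On the other hand, \eqref{eqn:positive} for $P^m$ gives
$$
g^m(x_0) = -t_m\big(\zeta + o(1)\big), \qquad
t_m = s^m_q(\theta_k) - s^m_p(\theta_k) \to 0^+ .
$$
The sector therefore contains $0$ for large $m$, which is a contradiction.

Thus $P$ is a solution. Since $\Mon$ is locally constant, $P \in \mM$.
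\end{proof}

Compactness is incompatible with the following consequence of automatic
transversality.

\begin{prop}
\label{prop:noncompact}
If $\fF$ has at least one factor, then $\mM$ is not compact.
\end{prop}

\begin{proof}
Choose a strand $j_0$ that is moved by the permutation of some factor of
$\fF$. This property is invariant under Hurwitz moves. Let $\chi \ge 0$ be a
nonzero smooth function supported in a short subinterval of $(0,2\pi)$, and
define
$$
\Psi : \mM \to \RR, \qquad
\Psi(P) = \int_0^{2\pi}\chi\, s_{j_0}\,d\theta .
$$
By Proposition~\ref{prop:automatic}, $\mM$ is a smooth manifold without
boundary. The same proposition shows that at a critical point $P$ of $\Psi$,
the strand $j_0$ bounds a graph over $\DD$ which is disjoint from the rest of
$C_P$. Such a graph persists when $P$ is replaced by $P + c$. Every factor of
$\Mon(P)$ would then fix the strand $j_0$, contrary to its choice. So $\Psi$
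has no critical points, and in particular no minimum.
\end{proof}

\begin{remark}
The factor $e^{-i\theta/2}$ in \eqref{eqn:bc} is useful even for positive
braids. Without it, whole sheets could escape to infinity along the lines
$\Gamma_j$, and Step~1 would fail. With $e^{-i\theta}$ in its place, the
winding count in the appendix would fail, as it must by
Example~\ref{ex:sharp}.
\end{remark}

\section{Hurwitz classes of factorizations}
\label{sec:factor}

We can now remove crossings from the diagram one at a time. The procedure
resembles the construction of Lagrangian fillings by pinching crossings in
\cite{EHK}. Write $W_k$ for the word $W$ with its $k$th letter deleted, so
that $W = T_kW_k$ in $B_d$. The remaining letters keep their original
position numbers.

\begin{lemma}
\label{lemma:insert}
If $I$ is a $\Delta$--subword of $W$ and $k\notin I$, then
$$
\fF(W,I) \sim \big(T_k,\ \fF(W_k,I)\big).
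$$
\end{lemma}

\begin{proof}
The tuple $\fF(W_k,I)$ is $\fF(W,I)$ with the factor $t_k$ omitted. Let $t$ be
the product of the factors that precede $t_k$. Then
$t\,u_k = \sigma_{i_1}\cdots\sigma_{i_{k-1}}$. Moving $t_k$ to the front by
Hurwitz moves leaves the other factors unchanged and replaces $t_k$ by
$t\,t_k\,t^{-1} = T_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
We prove (1) by induction on the number of factors of $\fF$. If there are
none, then $W = \Delta$, and we take $I$ to consist of all positions.
Otherwise, Lemma~\ref{lemma:realize}, Theorem~\ref{thm:compactness} and
Proposition~\ref{prop:noncompact} show that $\fF \sim (T_k,\fF')$ for some
$k$. Here $\fF'$ is a shorter factorization of $W_k\Delta^{-1}$. By induction
$\fF' \sim \fF(W_k,I)$ for some $I$, and Lemma~\ref{lemma:insert} gives
$\fF\sim\fF(W,I)$.

For (2), it remains to compare $\fF(W,I)$ and $\fF(W,I')$. The complements of
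the $\Delta$--subwords of $W$ are the facets of a subword complex, which is
pure and shellable by a theorem of Knutson and Miller \cite{KM}. In
particular, any two $\Delta$--subwords are joined by a chain in which
consecutive members differ by exchanging a single position. So we may assume
that $I\cup I'$ has one more element than~$I$.

Let $Q$ be the subword of $W$ in the positions $I \cup I'$. Apply
Lemma~\ref{lemma:insert} to delete the other letters, in the same order for
$I$ and for $I'$. This gives
$$
\fF(W,I)\sim\big(\mathcal G,\ \fF(Q,I)\big), \qquad
\fF(W,I')\sim\big(\mathcal G,\ \fF(Q,I')\big)
$$
with the same tuple $\mathcal G$. Both $\fF(Q,I)$ and $\fF(Q,I')$ consist of
the single factor $Q\Delta^{-1}$.
\end{proof}

\section{Fillings of transverse links}
\label{sec:fillings}

To deduce Theorem~\ref{thm:fillings}, we must show that a filling of
$K_\beta$ is determined by a factorization of the \emph{given} braid $\beta$.
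As in \cite{Wen}, we prescribe a holomorphic foliation near infinity and let
it extend over the interior. Pencils of pseudoholomorphic lines were used to
braid symplectic surfaces in \cite{BO,KK,ST}. We include the argument because
we need isotopies that fix the boundary. In \S\ref{subsec:braided} and
\S\ref{subsec:foliation}, the braid $\beta$ is arbitrary.

\subsection{Braided surfaces}
\label{subsec:braided}

Fix a smooth loop $\{b_j(\theta)\}$ representing $\beta$. A properly embedded
oriented surface $F\subset\CC^2$ is \emph{cylindrical} if it agrees with
$\{(re^{i\theta},b_j(\theta))\}$ outside a compact set. This end is
$\omega_0$--symplectic. Isotopies of cylindrical surfaces will always have
compact support.

We call $F$ \emph{braided} if $x|_F$ is an orientation preserving local
diffeomorphism, except at finitely many points in distinct fibers. Near each
of these points we require $F$ to be the complex curve $\{u = v^2\}$, for some
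oriented coordinates $u$ on the base and $v$ on the fibers. The monodromy of a
braided surface is a Hurwitz class of factorizations of $\beta$. Every class
occurs, and two surfaces with the same class are isotopic through braided
surfaces \cite{Rud2,Kam}.

Let $\varsigma\ge0$ be a rotation invariant $2$--form on $\CC$ with compact
support, which is positive on a large disk. For $N\ge0$, let $\phi_N$ be the
diffeomorphism of $\CC^2$ that changes only $|x|$ and satisfies
$$
\phi_N^*\omega_0 = \omega_0 + N x^*\varsigma .
$$
It takes cylindrical surfaces to cylindrical surfaces, and it preserves the
monodromy of braided ones.

\begin{lemma}
\label{lemma:braided}
Every Hurwitz class of factorizations of $\beta$ is the monodromy of a
symplectic braided surface, and this surface is unique up to symplectic
isotopy.
\end{lemma}

\begin{proof}
On a braided surface we have $x^*\varsigma\ge0$. Over the large disk this form
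vanishes only at the branch points, and there $\omega_0$ is positive. Hence,
for any compact family of braided surfaces, we can choose $\varsigma$ and $N$
so that $\phi_N$ makes every member symplectic. If a member $F$ is already
symplectic, then so is $\phi_{N'}(F)$ for every $N'\in[0,N]$. Both claims
follow.
\end{proof}

\subsection{Extending the foliation}
\label{subsec:foliation}

We use two theorems of Gromov \cite{Gro}; see also \cite[Chapter~9]{MS}.
First, suppose $J$ is tamed by a product form on $S^2\times S^2$ whose factors
have equal area. Then the $J$--holomorphic spheres in the class
$[\{*\}\times S^2]$ are the fibers of a smooth fibration, which depends
smoothly on $J$. Second, the group of compactly supported symplectomorphisms
of $(\CC^2,\omega_0)$ is connected.

\begin{prop}
\label{prop:braiding}
Every cylindrical symplectic surface is symplectically isotopic to a braided
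one.
\end{prop}

\begin{proof}
For large $R$, the part of $F$ over $\{|x|\ge R\}$ is nearly horizontal. We
can therefore choose an $\omega_0$--tame almost complex structure $J_0$, equal
to $i$ outside a compact set, for which both $F\cap\{|x|\le R+1\}$ and the
planes $\{x\}\times\CC$ with $|x|\ge R$ are holomorphic. Join $J_0$ to
$J_1 = i$ by a path $J_t$ of tame structures that keep these planes
holomorphic and equal $i$ outside a compact set.

Each $J_t$ extends to $\CP^1\times\CP^1$, where it is tamed by a product form
with equal areas. Gromov's foliation contains the vertical spheres with
$|x| \ge R$. Each of its leaves meets $\CP^1\times\{\infty\}$ once,
transversely. Labeling the leaves by these intersection points gives
submersions $\pi_t:\CC^2\to\CC$ with symplectic fibers. We have $\pi_t = x$
for $|x|\ge R$, and $\pi_1 = x$ everywhere.

For large $|y|$, the difference $\pi_t - x$ is a smooth function of $(x,1/y)$
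that vanishes at $1/y = 0$. Cutting it off far out is a $C^1$--small change.
This keeps the fibers symplectic and does not affect a neighborhood of $F$. So
we may assume that $\pi_t = x$ outside a compact set.

By positivity of intersections, $\pi_0|_F$ preserves orientation away from
finitely many tangencies between $F$ and the leaves. Near a tangency, in
suitable oriented coordinates on the base and the fiber, $F$ is a graph
$u = v^m + O(|v|^{m+1})$ with $m\ge2$. Cut off the remainder term, and then
perturb $v^m$ to a generic polynomial. After this $C^1$--small isotopy, $F$ is
braided with respect to $\pi_0$.

Choose a compactly supported isotopy $\Phi_t$ with $\Phi_0 = \Id$ and
$\pi_t\circ\Phi_t = \pi_0$. Then $F_t = \Phi_t(F)$ is braided with respect to
$\pi_t$. The forms $\omega_0 + N\pi_t^*\varsigma$ are symplectic for all
$N\ge0$. As in Lemma~\ref{lemma:braided}, we can choose $\varsigma$ and $N_0$
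so that $\omega_0 + N_0\pi_t^*\varsigma$ is positive on $F_t$ for every~$t$.

Now consider the path of pairs
$$
\big(\phi_N(F_t),\ (\phi_N)_*(\omega_0 + N\pi_t^*\varsigma)\big),
$$
in which first $N$ runs from $0$ to $N_0$ with $t = 0$, and then $t$ runs from
$0$ to $1$. In each pair the surface is symplectic for the form. All the forms
equal $\omega_0$ outside a fixed compact set, and the first and last equal
$\omega_0$ everywhere. Since $H^2_c(\CC^2) = 0$, Moser's argument turns this
path into an $\omega_0$--symplectic isotopy from $F$ to
$\Theta(\phi_{N_0}(F_1))$, where $\Theta$ is a compactly supported
symplectomorphism. Gromov's second theorem joins $\Theta$ to the identity, and
$\phi_{N_0}(F_1)$ is braided.
\end{proof}

\subsection{Fillings in the ball}

\begin{proof}[Proof of Theorem~\ref{thm:fillings}]
We first pass to conical ends. Near $S^3$, a filling can be written as
$\{e^aK_a(t)\}$, where the $K_a$ are parametrized transverse links and
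$a\le0$ is small. If we replace $K_a$ by $K_{h(a)}$, the symplectic condition
is affine in $h'$, and it holds for $h' = 0$ and for $h' = 1$. It therefore
holds for $0\le h'\le1+\epsilon$. So every filling is equivalent to one that
is conical near $S^3$, and we extend it to $\CC^2$ by the cone over $K$.

Suppose two such extensions are joined by a compactly supported symplectic
isotopy. Scaling this isotopy into $B^4$ shows that the two fillings are
equivalent. It thus suffices to construct such an isotopy.

A transverse isotopy from $K$ to $K_\beta$ extends to a contact isotopy of
$S^3$. Lift it to a homogeneous Hamiltonian isotopy of $\CC^2\setminus\{0\}$,
and cut off the Hamiltonian near the origin. This reduces us to the case
$K = K_\beta$. After scaling, the two extended fillings $F$ and $F'$ are
compact over $\{|x|\le1\}$ and equal to the cone over $\{|x|\ge1\}$.

For a positive function $\varrho$ on $[1,\infty)$ with $\varrho(r) = r$ near
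$1$, let $F^\varrho$ be the result of replacing the end of $F$ by
$$
\{(re^{i\theta},\varrho(r)\,b_j(\theta))\ |\ r\ge1\}.
$$
On this end,
$\omega_0 = (r + \varrho\varrho'\,\Im(\bar b_jb_j'))\,dr\wedge d\theta$. By
\eqref{eqn:small}, the end is symplectic whenever $|\varrho\varrho'|\le2r$.
This is a convex condition on $\varrho^2$.

Choose $\varrho_1$ satisfying this condition and constant for large $r$. Then
$F^{\varrho_1}$ and $(F')^{\varrho_1}$ are cylindrical, for a rescaled loop
representing $\beta$. By Proposition~\ref{prop:braiding},
Theorem~\ref{thm:factor}(2) and Lemma~\ref{lemma:braided}, they are joined by
a symplectic isotopy with compact support in some region $\{|x| < R\}$.

Now choose $\varrho_2$ satisfying the same condition, with
$\varrho_2 = \varrho_1$ on $[1,R]$ and $\varrho_2(r) = r$ for large $r$. The
same isotopy joins $F^{\varrho_2}$ to $(F')^{\varrho_2}$. By convexity, these
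surfaces are symplectically isotopic with compact support to $F$ and $F'$
respectively. This proves uniqueness.

If $\beta$ is quasipositive, Lemma~\ref{lemma:braided} provides a cylindrical
symplectic surface. Making its end conical as above and rescaling gives a
filling. In particular, the closure of a positive braid has a filling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obstruction}]
We have just seen that (2) implies (1). Conversely, a filling gives a
cylindrical symplectic surface as above, and Proposition~\ref{prop:braiding}
then gives a factorization of $\beta$. The equivalence of (2) and (3) follows
from Theorem~\ref{thm:factor}(1) and the definition of $\fF(W,I)$.
\end{proof}

\appendix

\section{Fredholm theory and automatic transversality}
\label{sec:Fredholm}

\subsection{The linearized problem}

Let $E$ be a finite-dimensional complex vector space, and let
$L\subset\p\DD\times E$ be a smooth totally real subbundle of maximal rank.
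Consider the operator $a\mapsto a|_{\p\DD} \bmod L$, from holomorphic maps
$\DD\to E$ of class $C^{1,\alpha}$ to $C^{1,\alpha}$--sections of $E/L$. We
use the following classical facts \cite{Vek}. This operator is Fredholm. The
map $a$ is smooth whenever its image is. The annihilator of the range consists
of smooth sections of the dual bundle.

Let $P$ be a solution in the sense of \S\ref{sec:compactness}. For a
holomorphic map that is $C^{1,\alpha}$--close to $P$, we label the boundary
roots $y_j$ by continuity. Such a map is a solution if and only if
\begin{equation}
\label{eqn:nonlinear}
\Re\psi_\theta^{-1}\big(e^{i\theta/2}y_j(\theta)\big) = f_j(\theta)
\qquad\text{for all $j$}.
\end{equation}
Indeed, \eqref{eqn:positive} is an open condition, and smoothness follows from
elliptic regularity for totally real boundary conditions.

A variation $a:\DD\to V$ of $P$ moves the roots by
$\dot y_j = -a(y_j)/\p_yP(y_j)$. Define
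$$
\tau_j(\theta) = e^{-i\theta/2}\,
d\psi_\theta\big(f_j + is_j\big)(i), \qquad v_j = \dot y_j/\tau_j .
$$
Both are odd tuples. Let $L_\theta\subset V$ be the totally real subspace on
which all the $v_j(\theta)$ are real. Up to a bundle isomorphism, the
linearization of \eqref{eqn:nonlinear} is the operator
$\mathbf Da = a|_{\p\DD} \bmod L$. For $a \in \ker\mathbf D$, the variation of
$s_j$ is~$v_j$.

\begin{defn}
Let $(\rho_j)$ be an odd tuple of smooth real functions. A \emph{multiplier}
for $\rho$ is a smooth map $\eta:\DD\to V$, holomorphic in the interior, such
that $\eta(0) = 0$ and
\begin{equation}
\label{eqn:multiplier}
\Re\big(\eta(e^{i\theta})(y_j(\theta))\cdot\tau_j(\theta)\big) = \rho_j(\theta)
\qquad\text{for all $j$}.
\end{equation}
We regard $\eta$ as a function of $(x,y)$ and restrict it to~$C_P$.
\end{defn}

\begin{lemma}
\label{lemma:duality}
If the only multiplier for $\rho = 0$ is zero, then $\mathbf D$ is surjective.
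If $\int_0^{2\pi}\sum_j\rho_jv_j\,d\theta = 0$ for all $a\in\ker\mathbf D$,
then $\rho$ has a multiplier.
\end{lemma}

\begin{proof}
For $x\in\DD$, define a pairing on $V$ by letting $\langle\eta,a\rangle_x$ be
minus the coefficient of $y^{d-1}$ in the remainder of $\eta a$ modulo $P(x)$.
In the monomial basis, its matrix is holomorphic in $x$ and antitriangular,
with entries $-1$ on the antidiagonal. So it identifies $V$ with $V^*$
holomorphically over all of $\DD$. On the boundary, Lagrange interpolation
gives
$$
\langle\eta,a\rangle = -\sum_j\frac{\eta(y_j)\,a(y_j)}{\p_yP(y_j)}
= \sum_j\eta(y_j)\,\tau_j\,v_j .
$$
Thus \eqref{eqn:multiplier} says that $\Re\langle\eta,\cdot\rangle$ restricts
to $\sum\rho_jv_j$ on $L$.

An element of the annihilator of the range of $\mathbf D$ is a smooth map
$\eta:\p\DD\to V$ such that $\Re\langle\eta,\cdot\rangle$ vanishes on $L$, and
$\int\Re\langle\eta,a\rangle\,d\theta = 0$ for all holomorphic $a$. By Fourier
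expansion in $V^*$, the second condition means that $\eta$ extends
holomorphically with $\eta(0) = 0$. This proves the first claim.

For the second, write $\eta = x\eta'$ and apply the classical facts to the
operator $\eta'\mapsto\Re\langle x\eta',\cdot\rangle|_L$. The annihilator of
its range consists of the smooth sections $a$ of $L$ such that
$\int\Re\langle x\eta',a\rangle\,d\theta = 0$ for all holomorphic $\eta'$.
These are the sections that extend holomorphically, that is, the elements of
$\ker\mathbf D$. Since the range is closed, the claim follows.
\end{proof}

\subsection{Winding numbers}

What follows is a version of the automatic transversality argument of
\cite{Gro,HLS}, with an inhomogeneous term on the boundary.

\begin{lemma}
\label{lemma:winding}
Let $\eta$ be smooth on the annulus $\{r\le|z|\le1\}$, holomorphic in its
interior, and nowhere zero on $\{|z| = r\}$. Let $\tau$ be a smooth nowhere
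zero complex function on $\{|z| = 1\}$. Suppose that
$\varphi\cdot\Re(\eta\tau)\ge0$ for some smooth real function $\varphi$ on
$\{|z|=1\}$ with exactly $2N$ zeros. Then
$$
\wind\big(\eta|_{|z| = r}\big) + \wind(\tau)\le N .
$$
\end{lemma}

\begin{proof}
The function $\tau$ is a positive multiple of $z^{\wind(\tau)}e^{g}$ for some
holomorphic $g$ on $\DD$. Absorbing this factor into $\eta$, we may assume
that $\tau = 1$.

Let $h$ be holomorphic on $\DD$ with $\Re h = \varphi$ on $\p\DD$. By adding
an imaginary constant, we may assume that $h\ne0$ at the zeros of $\varphi$.
For $\epsilon > 0$, the real part of $\eta + \epsilon h$ can vanish on $\p\DD$
only at those $2N$ points. For all small $\epsilon > 0$, the function
$\eta + \epsilon h$ itself does not vanish there. Its winding number on
$\p\DD$ is then at most $N$. By the argument principle, this number is at
least its winding number on $\{|z| = r\}$, which equals that of $\eta$.
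\end{proof}

\begin{prop}
\label{prop:automatic}
For every solution $P$, the operator $\mathbf D$ is surjective. Hence the
solutions form a smooth manifold with tangent space $\ker\mathbf D$ at $P$.
Moreover, let $\chi\ge0$ be a nonzero smooth function supported in a short
subinterval of $(0,2\pi)$, and suppose that
$$
\int_0^{2\pi}\chi\,v_{j_0}\,d\theta = 0
\qquad\text{for all $a\in\ker\mathbf D$}.
$$
Then the irreducible component of $C_P$ containing the strand $j_0$ is a graph
over $\DD$, and it is disjoint from all other components.
\end{prop}

\begin{proof}
Let $\rho$ be either zero, or the odd tuple which on $[0,2\pi]$ has
$\rho_{j_0} = \chi$ and all other entries zero. Suppose $\eta$ is a multiplier
for $\rho$. Let $\Sigma$ be a component of the normalization of $C_P$ on which
$\eta$ is not identically zero, and let $m \ge 1$ be its degree over $\DD$.

Take $r < 1$ so that the discriminant has no zeros in $\{r\le|x|\le1\}$, and
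$\eta|_\Sigma$ has no zeros over $\{|x| = r\}$. Let $Z$ be the number of zeros
of $\eta|_\Sigma$ over $\{|x| < r\}$, with multiplicity. Since $\eta = x\eta'$
with $\eta'$ holomorphic, we have
\begin{equation}
\label{eqn:lower}
Z\ge m .
\end{equation}

Pull back the part of $\Sigma$ over $\{r\le|x|\le1\}$ by the double cover of
this annulus. The result is a disjoint union of annuli, on whose outer
boundary circles $\tau$ and $\rho$ are single-valued. The winding numbers of
$\eta$ on the inner circles add up to $2Z$.

The winding numbers of $\tau$ add up to $-m$. Indeed, the factor
$e^{-i\theta/2}$ contributes $-m$. The other factor contributes nothing,
because the function $(\theta,z)\mapsto d\psi_\theta(z)(i)$ is nowhere zero
and is constant for large~$|z|$.

Apply Lemma~\ref{lemma:winding} to each annulus. If $\rho$ vanishes on
$\p\Sigma$, we can take $N = 0$ on all of them. This gives $2Z - m\le0$, which
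contradicts \eqref{eqn:lower}. So $\eta$ vanishes identically on every
component on whose boundary $\rho$ vanishes. In particular, a multiplier for
$\rho = 0$ vanishes on $C_P$. It has degree less than $d$ in $y$, and $C_P$ is
reduced, so it is zero. By Lemma~\ref{lemma:duality}, $\mathbf D$ is
surjective.

Under the hypothesis on $\chi$, Lemma~\ref{lemma:duality} provides a
multiplier $\eta$ for the nonzero choice of $\rho$. It is not identically zero
on the component $\Sigma$ containing the strand $j_0$, and it vanishes on all
other components. On the double cover, $\rho$ is supported in two short arcs,
and it has constant sign on each. We can therefore take $N = 1$ on at most one
annulus and $N = 0$ on the rest. This gives
$$
2Z - m\le1 .
$$
Together with \eqref{eqn:lower}, it forces $m = Z = 1$.

Thus $\Sigma$ is a graph. Since $r$ can be taken arbitrarily close to $1$, the
function $\eta'$ has no zeros in the interior of $\Sigma$. But $\eta'$ is a
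holomorphic function of $(x,y)$ which vanishes on all other components of
$C_P$. So none of them meets $\Sigma$ in the interior, and none meets it on
the boundary because the strands are distinct.
\end{proof}

\end{document}
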